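# Topological Bose-Mott Insulators in Optical Superlattices of Any Dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the repulsive Bose-Hubbard model in a periodic or quasiperiodic superlattice of any dimension $d$, at any coupling. We prove that every density plateau survives small changes of the superlattice wave vectors, and that its filling is an integer combination of the minors of their matrix. The plateau alone implies a unique gapped ground state for all twisted boundary conditions. The many-body Chern numbers are derivatives of the same polynomial, and a nonzero one forces edge states. Plateaus with $d$-th Chern number $\pm1$ exist for every positive hopping and repulsion, and can be identified from density profiles.

*Introduction.—* An optical superlattice makes the Bose-Hubbard (BH) model a simple setting for interacting topological matter. Zhu, Wang, Chan and Duan [1] found numerically that the chain of period three has Mott insulators with Chern numbers $\pm1$ and edge states. For hard-core bosons, which map to free fermions, they read these numbers from density plateaus through the Středa formula. Related numerical studies treated other fillings and incommensurate chains [2].

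For free particles the general principle is gap labelling [3], and the labels of two- and three-dimensional quasicrystals are higher Chern numbers [4]. With interactions, a Diophantine relation for the first Chern number holds if a unique gapped ground state is assumed [5], and Hofstadter gaps keep their labels for weakly interacting fermions [6]. Else, Huang, Prem and Gromov [7] predicted the filling formula in all dimensions from a field theory of invertible phases. Quantization of the associated higher pump has been proved in two dimensions for invertible states with finite-dimensional sites [8].

In this Letter, we prove the filling formula for the BH model in every dimension and identify its coefficients. We assume only a plateau in the equation of state. A spectral gap, invertibility, weak coupling and an occupation cutoff are not assumed. We then construct plateaus with a nonzero Chern number of the highest order.

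*BH model in a superlattice.—* On $\mathbb Z^d$ let
$$H=-J\sum_{\langle xy\rangle}(b_x^\dagger b_y+{\rm h.c.})+H_U+\sum_x[v(\alpha x+\delta)-\mu]\,n_x,\tag{1}$$
where $H_U=\frac U2\sum_x n_x(n_x-1)$ and $J,U>0$. The function $v$ is smooth on $\mathbb T^D=\mathbb R^D/\mathbb Z^D$, $\alpha$ is a real $D\times d$ matrix, and $\delta\in\mathbb T^D$. Reference [1] is the case $d=D=1$ with a cosine.

Let $e(\mu,\alpha)$ be the thermodynamic ground-state energy per site, averaged over $\delta$. The filling is $\nu=-\partial_\mu e$. A *plateau* is an open interval of $\mu$ on which $\nu$ is constant. For rational $\alpha$, this means a plateau common to all $\delta$.

The model fits on the torus $\Lambda=\mathbb Z^d/B\mathbb Z^d$, $\det B>0$, when $B$ and $M=\alpha B$ are integer matrices. Write $X=\binom BM$, with columns $X_1,\dots,X_d$. Let $L$ be the least distance between opposite faces of the period cell. We call the torus *large* if $L$ exceeds a fixed constant and $|\Lambda|\le L^{2d}$.

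Let the wave function gain $e^{i\theta_i}$ when one atom is translated by the $i$-th column of $B$. With $A_s=i\langle\Psi|\partial_s\Psi\rangle$, the Chern numbers of the ground state $\Psi$ are [9]
$$\mathcal C_{ai}=\frac1{2\pi}\int_0^{2\pi}\!d\theta_i\int_0^1\!d\delta_a\,(\partial_{\theta_i}A_{\delta_a}-\partial_{\delta_a}A_{\theta_i}).\tag{2}$$

**Theorem 1.** Let $\mu_0$ lie in a plateau at $\alpha_0$. There are an alternating $d$-linear form $c$ on $\mathbb R^{d+D}$ with integer coefficients, constants $\Delta,\kappa>0$, and a neighbourhood of $(\mu_0,\alpha_0)$ in which the following hold.

(a) The filling is
$$\nu=c\binom{\mathbb 1}{\alpha}=\sum_{|I|=|I'|}c_{II'}\det\alpha_{II'},\qquad c_{II'}\in\mathbb Z.\tag{3}$$
The sum runs over all minors of $\alpha$, including the empty minor $1$.

(b) On every large torus, for all $\theta$ and $\delta$, the ground state is unique, contains $c(X)$ atoms, and has a gap of at least $\Delta$.

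(c) Its Chern numbers are $\mathcal C_{ai}=\partial c(X)/\partial M_{ai}$.

(d) Set $\theta=0$ and cut the torus open across its $i$-th cycle. If $\mathcal C_{ai}\ne0$, every $\mu$-interval of length $e^{-\kappa L}$ contains a jump of the ground-state atom number for some $\delta_a$. The density added at a jump is $O(e^{-\kappa r})$ at distance $r$ from the cut.

As for free particles [4], we call the coefficients of the $k\times k$ minors $k$-th Chern numbers. Every plateau with noninteger filling thus has a nonzero Chern number of some order $k\ge1$. For $d=D=1$ the theorem reads $\nu=c_\emptyset+\mathcal C\alpha$, which is the Středa formula used in [1], now at finite $U$.

Below, $C$ and $\kappa$ are positive constants that do not depend on system size and may change from line to line.

*A comparison inequality.—* A *system* consists of a finite set of sites, an imaginary-time period $\beta$, and
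$$H(t)=\sum_{xy}h_{xy}(t)b_x^\dagger b_y+H_U-\sum_x\lambda_x(b_x+b_x^\dagger).\tag{4}$$
Here $h$ is real and piecewise continuous, $h_{xy}\le0$ for $x\ne y$, and $\lambda_x\ge0$. We allow $h$ to be nonsymmetric, and we allow a permutation of the sites when time closes up.

The Dyson expansion of $Z={\rm Tr}\,{\rm T}e^{-\int H}$ is a sum over worldlines with nonnegative weights. For $z=(t,x)$ put $G(z,z')=\langle{\rm T}\,b(z)b^\dagger(z')\rangle\ge0$ and $m(z)=\langle b(z)\rangle$. At equal times we take the normally ordered limit. Products of kernels include a sum over sites and an integral over time.

**Lemma 1.** Take a system without sources and a second system, marked by a tilde, with the same $U$. Let $0\le f\le1$ be smooth in $t$, and identify the two space-times on the support of $f$ and the neighbouring sites. Then
$$f(z)G(z,z')\le\tilde G(z,z')f(z')+(\tilde G\mathcal VG)(z,z')+\tilde m(z)\!\int\! f\tilde\lambda\,G(\cdot,z'),\tag{5}$$
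where $\mathcal V$ is local in time:
$$\mathcal V_{xy}=|\partial_tf_x|\delta_{xy}+|f_x-f_y|\max(|h_{xy}|,|\tilde h_{xy}|)+\min(f_x,f_y)|h_{xy}-\tilde h_{xy}|.$$

The proof adapts the switching argument by which Heeney, Lis, Ryan and Ueltschi obtained Simon–Lieb inequalities for dimers and hard-core bosons [10]; see also [11]. The form needed here covers soft-core bosons and two different Hamiltonians.

*Proof.* Choose a time step $\tau$, rounding the periods to multiples of it. Split each site into $K=\lfloor1/(\tau U)\rfloor$ channels, with $b_x=K^{-1/2}\sum_ka_{xk}$. Let $\Pi$ allow at most one atom per channel, and let $\Gamma$ denote second quantization. Consider the trace of the time-ordered product of
$$\Pi\,e^{\tau\sum\lambda_xb_x^\dagger}\,\Gamma(W)\,e^{\tau\sum\lambda_xb_x},\qquad W_{xk,yk'}=(1-\tau h)_{xy}/K\ge0.$$
The operator $\Gamma(W)$ is supported on the Fock space of the $b_x$. The compression of $\Pi$ to that space is $\prod_x\prod_{k<n_x}(1-k/K)$. This is $1-\tau H_U+O(\tau^2)$ on each occupation state. For any $E$, it lies between $0$ and $e^{-\tau H_U}\le e^{\tau(C_E-EN)}$, where $N$ is the atom number.

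Expand in hops and source events. With the initial state and the number of events fixed, we obtain Riemann sums for the terms of the Dyson series. The whole sum is dominated by that of free bosons with an extra energy $E$ per atom. For large $E$ this stays bounded uniformly in $\tau$, even if each event and each initial atom receives a factor $2$. The tails are therefore uniformly small. Hence the discrete $Z$, $m$ and $G$ are bounded and converge as $\tau\to0$, for $G$ at unequal times.

The matrix elements of $\Pi\Gamma(W)\Pi$ are permanents, so the trace counts matchings. Give each triple (time, site, channel) an in-vertex and an out-vertex, joined by an edge of weight $1$ that represents an empty channel. Join out-vertices to the in-vertices of the next time with weights $W$. An unmatched vertex has weight $\tau\lambda_x/\sqrt K$. Inserting $a$ or $a^\dagger$ deletes an out-vertex or an in-vertex, respectively. Write $Z(p,p')$ for the sum with $p,p'$ deleted. Then $G$ is $K^{-1}Z(p,p')/Z$ summed over both channels.

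Let $Q=\{f>s\}$. Split each edge inside $Q$ into a *common* edge, carrying the smaller of its two weights, and a parallel edge carrying the excess. Call all edges that are not common *private*.

Take a pair of matchings counted by $Z(p,p')\tilde Z$, with $p\in Q$. Starting at $p$, follow edges of the second and first matchings alternately, as long as they are common. Exchange the two matchings along this path, which preserves the weight. The path ends in one of three ways.

1. It reaches $p'$. The new pair is counted by $Z\tilde Z(p,p')$.
2. It meets a private edge, with in-vertex $u$ and out-vertex $u'$. Delete that edge. Whichever matching contained it, the new pair is counted by $\tilde Z(p,u)Z(u',p')$.
3. It stops at an out-vertex $u'$ left unmatched by the second matching. Apart from the weight of $u'$, the new pair is counted by $\tilde Z(p)Z(u',p')$.

Given the ending, the path can be retraced from $p$, so each map is injective. Divide by $Z\tilde Z$, sum over channels, and integrate over $0<s<f(z)$. On the right-hand side extend the integral to $0<s<1$. The private weights then integrate to at most $\tau\mathcal V+o(\tau)$, and $\tau\to0$ gives (5). ∎

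Taking $f=1$ in both orders shows that, without sources,
$$|\partial_\zeta G|\le G\,|\partial_\zeta h|\,G\tag{6}$$
for any parameter $\zeta$.

We also need a density bound. Consider a static system with symmetric nearest-neighbour hopping at most $J$, with $\beta\ge1$ and $\lambda_x\le m_x$. The energy–entropy inequality [12] gives
$$\beta\langle b_x^\dagger[H,b_x]\rangle\ge\langle n_x\rangle\ln\frac{\langle n_x\rangle}{\langle n_x\rangle+1}\ge-1.$$
At a site of maximal density $\bar n$, this implies $U(\bar n^2-\bar n)\le1+(2dJ+1-h_{xx})\bar n$. Using also Cauchy–Schwarz and convexity in $t$, we get
$$\langle n_x\rangle\le n_*,\qquad G\le n_*+1,\tag{7}$$
where $n_*$ depends on the on-site energies only through a lower bound.

Removing a bond thus changes the ground-state energy by at most $2Jn_*$. The $\delta$-averaged energy density of a cube of side $\ell$ therefore converges with error $O(1/\ell)$, uniformly in $\alpha$. So $e$ exists and is continuous in $\alpha$.

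*From a plateau to exponential decay.—* Edge states can close the gap of a finite cube. We remove their effect with self-consistent sources, in the spirit of the approximating Hamiltonian method, and use the plateau to show that the sources vanish in most of the bulk.

**Lemma 2.** Suppose $e(\cdot,\alpha_0)$ is affine on $[\mu_0-g,\mu_0+g]$. There is a constant $A$ with the following property. For all $R,\eta>0$ and $\phi\in\mathbb T^D$, there is a static system with hopping $J$ and $\beta>2R$, containing the box $|x|_\infty\le R$, such that:

- in the box, $|h_{xx}-v(\alpha_0x+\phi)+\mu_0|\le\eta$ and $\lambda_x\le m_x\le\eta$;
- Eq. (7) holds, and $G-m\otimes m$ has $L^2$ operator norm at most $A$.

*Proof.* Take (1) at $(\mu_0,\alpha_0)$ on a cube of side $\ell$, with $\beta=\ell$. Add $-\sum(\bar\lambda_xb_x+\lambda_xb_x^\dagger)$, and let $F(\lambda)$ be the free energy. Minimize $F(\lambda)+A\|\lambda\|^2$ over complex $\lambda$, with $A\ge1$. A minimizer exists because $F\ge-C\ell^d-C\sum|\lambda_x|^{4/3}$. It can be taken nonnegative because $Z(\lambda)\le Z(|\lambda|)$.

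Stationarity gives $m=A\lambda$, so (7) applies. Positivity of the complex Hessian gives $\int_0^\beta(G-m\otimes m)\,dt\le A$ as a matrix. At Matsubara frequency $\omega$, the spectral representation has weights $(p_k-p_l)/(E_l-E_k-i\omega)$, where the $p_k$ are Gibbs probabilities. Their moduli are largest at $\omega=0$. Cauchy–Schwarz then gives the norm bound.

Displace the Gibbs state by $b_x\to b_x\pm sm_x$, with $0<s\le1$. The entropy is unchanged, and the two atom numbers differ by $4s\|m\|^2$. By (7), the mean of the two source-free energies rises by at most $C_1s^2\|m\|^2$, with $C_1$ independent of $A$. Before displacement, the source-free free-energy functional equals $F(\lambda)+2\lambda\cdot m\le F(0)+\|m\|^2/A$. Use the displaced states as trial states at $\mu_0\pm g$ and add the two inequalities:
$$(4gs-2C_1s^2-2/A)\|m\|^2\le2F_{\mu_0}-F_{\mu_0+g}-F_{\mu_0-g}=:\mathcal D(\delta).\tag{8}$$
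The free energies on the right have no sources. With $s=\min(1,g/C_1)$ and $A=1+2/(gs)$, the coefficient on the left is at least $gs$.

Free and ground-state energies differ by $O(\ell^d/\beta)$. The plateau therefore gives $\int\mathcal D\,d\delta=o(\ell^d)$.

Let $O$ be a small neighbourhood of $\phi$. Let $P(\delta)$ count the sites farther than $R$ from the boundary with $\alpha_0x+\delta\in O$. For large $\ell$, $\int P\,d\delta\ge|O|\ell^d/2$. Hence for some $\ell$ and $\delta$ the ratio $\mathcal D/P$ is as small as we wish. By (8), $m$ is then as small as we wish on the box around one of these sites. Take that site as the origin. ∎

Now consider space-time tori
$$\mathcal T=(\mathbb R\times\mathbb Z^d)/\hat B\mathbb Z^{d+1},\qquad\hat B=\begin{pmatrix}\beta&0\\B_0&B\end{pmatrix},\quad B_0\in\mathbb Z^d.$$
Let $L_0,\dots,L_d$ be the distances between opposite faces, and $\hat L$ their minimum. A source-free system on $\mathcal T$ with hopping $J$ is *admissible* if two conditions hold. First, $\hat L$ is large compared with $R$. Second, on each space-time box of radius $R$, $h_{xx}(t)$ is within $\eta$ of $v(\alpha_0x+\phi)-\mu_0$ for some $\phi$.

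**Lemma 3.** For $R$ large and $\eta$ small, every admissible system satisfies $G(z,z')\le Ce^{-\kappa|z-z'|}$.

*Proof.* We patch local Green functions together, as in the geometric resolvent method for one particle. Let $f_p$, $p\in\mathcal T$, be the translates of a fixed bump function scaled to radius $R/2$. Then $S=\int f_p(z)^2dp$ is independent of $z$ and of order $R^{d+1}$.

For each $p$, take a system from Lemma 2 with $\|\tilde m_p\|_2\le\eta$ on the space-time box around $p$. Finitely many systems suffice. Multiply (5) by $f_p(z)/S$ and integrate over $p$. This gives $G\le\mathcal A+\mathcal KG$, where
$$\mathcal A=\frac1S\int dp\,f_p\tilde G_pf_p,\qquad\mathcal K=\frac1S\int dp\,f_p(\tilde G_p\mathcal V_p+\tilde m_p\otimes f_p\tilde\lambda_p).$$
Each integrand of $\mathcal K$ acts within one box and has norm at most $CA(R^{-1}+\eta)$. The boxes cover each point with multiplicity $O(S)$. By Cauchy–Schwarz, $\|\mathcal K\|\le CA(R^{-1}+\eta)$, with $C$ independent of $R$ and $\eta$. Fix $R$ and $\eta$ so that this is at most $1/2$.

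Iteration gives $G\le\sum_n\mathcal K^n\mathcal A$. Both kernels are bounded and have range $O(R)$. The $n$-th term is therefore at most $C2^{-n}$ pointwise, and it vanishes beyond distance $C(n+1)R$. ∎

Suppose an admissible system agrees, within distance $r$ of $z$, with any other source-free system. Apply (5) in both orders, with $f=1$ within distance $r/2$. We obtain the locality estimate
$$|G-\tilde G|(z,z')\le Ce^{-\kappa r}\sup\tilde G,\qquad|z-z'|\le1.\tag{9}$$

*Quantization of the filling.—* Without sources the worldlines are closed. Their total displacement is $\hat B\mathbf w$, where $\mathbf w=(w_0,\dots,w_d)$ is an integer vector and $w_0=N$. We first show that $\mathbf w$ hardly fluctuates.

Choose a smooth $\psi$ with $\psi(s+1)=\psi(s)+1$ and $\psi'$ supported in $[0,\frac14]+\mathbb Z$. Put $\xi=(\hat B^{-1}z)_k$. Then $w_k$ equals the total increment of $\psi(\xi)$ along the worldlines, and also that of $\psi(\xi+\frac12)$. Weight these two expressions exponentially, with parameters $\zeta$ and $\zeta'$. This changes $h$ in two slabs at distance at least $L_k/4-2$. By (6) and Lemma 3,
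$${\rm Var}\,w_k=\partial_\zeta\partial_{\zeta'}\ln Z\le{\rm tr}\big(|\partial_\zeta h|G|\partial_{\zeta'}h|G\big)\le C|\mathcal T|e^{-\kappa L_k}.\tag{10}$$
When this is small, there is an integer $\bar w_k$ for which ${\rm Prob}(w_k\ne\bar w_k)$ and $|\langle w_k\rangle-\bar w_k|$ are at most $4\,{\rm Var}\,w_k$. This integer is constant under continuous admissible deformations, including changes of $\delta$ and small changes of $\mu$. We may therefore compute it at $\mu_0$.

The mean is given by $\hat B\langle\mathbf w\rangle=\int_{\mathcal T}\mathbf j$, where $j_0=\langle n_x\rangle$ and $j_i=J\langle b^\dagger_{x+e_i}b_x-b_x^\dagger b_{x+e_i}\rangle$. Consider phases $\delta+\hat\alpha z$, with $\hat\alpha$ in a small ball around $(0,\alpha_0)$. We claim that $\mathbf j$ has an infinite-volume limit that is smooth in $\hat\alpha$.

On the cubic space-time torus of side $\ell$, use the phase
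$$\delta+\hat\alpha_\ell z+(\hat\alpha-\hat\alpha_\ell)s_\ell(z).$$
Here $\ell\hat\alpha_\ell$ is an integer matrix nearest to $\ell(0,\alpha_0)$. The map $s_\ell$ applies to each coordinate the $\ell$-periodic triangle wave that is the identity on $[-\ell/4,\ell/4]$. These systems are admissible. By (9), their currents at the origin satisfy $|\mathbf j_{\ell+1}-\mathbf j_\ell|\le Ce^{-\kappa\ell}$.

Each derivative in $\hat\alpha$ inserts factors bounded by $N$ times a power of $\ell$. Since $H_U\ge\frac U2(N^2/|\Lambda|-N)$, a sector with $N>C|\Lambda|$ contributes at most $e^{-N}$ in trace norm, while $Z\ge1$. So every $C^k$ norm of $\mathbf j_\ell$ grows at most polynomially in $\ell$. The interpolation inequality $\|u\|_{C^k}^2\le C_k\|u\|_{C^0}\|u\|_{C^{2k}}$ shows that $\mathbf j_\ell$ converges with all derivatives, which proves the claim.

Let $\bar{\mathbf j}(\hat\alpha)$ be the $\delta$-average of the limit. For $\hat M=(M_0,M)$ and $\hat X=\binom{\hat B}{\hat M}$, now with real entries, define
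$$\mathbf F(\hat X)=\det\hat B\;\hat B^{-1}\,\bar{\mathbf j}(\hat M\hat B^{-1}).$$
This function is smooth and homogeneous of degree $d$ on a connected open cone. When the entries other than $\beta$ are integers, the phase $\delta+\hat M\hat B^{-1}z$ fits on $\mathcal T$. Equations (9) and (10) then give
$$|\mathbf F(\hat X)-\bar{\mathbf w}|\le C|\mathcal T|e^{-\kappa\hat L}.\tag{11}$$

This forces $\mathbf F$ to be a polynomial. Take any $d$-th order finite difference of $\mathbf F$, with unit steps, at an integer point nearest to $r\hat X$. As $r\to\infty$, homogeneity makes it converge to the corresponding derivative at $\hat X$. By (11), its distance from the integers tends to zero. So all $d$-th derivatives of $\mathbf F$ are integers, and by continuity they are constant.

Next let $g$ be a matrix whose first row is $(g_{00},0,\dots,0)$. The definition gives
$$\mathbf F(\hat Xg)=\det g\;g^{-1}\mathbf F(\hat X)\tag{12}$$
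for $g$ near the identity, and hence for all invertible $g$ of this form. Diagonal $g$ show that $F_k$ is independent of column $k$ and linear in each other column. Permutations of columns $1,\dots,d$ show that $F_0$ is alternating. Thus
$$F_0=c(X_1,\dots,X_d).$$
The coefficients of $c$ are $d$-th derivatives, so they are integers.

By (12), adding $s$ times column $i$ to column $0$ changes $F_i$ by $-sF_0$. Also, $F_i=0$ when $B_0=M_0=0$, because a static system with real symmetric hopping carries no current. Since $F_i$ is linear in column $0$ and independent of column $i$, it follows that
$$F_i=-c\Big(X_1,\dots,X_{i-1},\tbinom{B_0}{M_0},X_{i+1},\dots,X_d\Big).\tag{13}$$
So $\mathbf F$ is integer valued on the tori, and $\bar{\mathbf w}=\mathbf F$ whenever the bound (11) is small.

*The energy gap and the Chern numbers.—* Take the static model on a large torus, first at $\theta=0$. By (10), ${\rm Var}\,N$ is small for all $\beta\ge L$ and tends to zero as $\beta\to\infty$. All ground states therefore have $N=c(X)$, and the Perron–Frobenius theorem gives uniqueness. Taking $B=\ell\mathbb 1$ and $\ell\to\infty$ proves (3) for rational $\alpha$. Continuity of $e$ extends it to all nearby $\alpha$, which proves (a).

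For the gap, put $k_\beta(t)=\sum_x\langle e^{tH}b_x^\dagger e^{-tH}b_x\rangle_\beta$. If $H_1$ is the one-body part of $H$, then $k_\beta'(0)=2\langle H\rangle-\langle H_1\rangle$. Convexity and the tail bound on $N$ give $0\le k_\beta''\le C|\Lambda|^4$.

For $\beta'\ge\beta\ge L$, Eq. (9) shows that $\langle H_1\rangle$ and $k(t)$, $0\le t\le1$, differ between the two periods by at most $C|\Lambda|e^{-\kappa\beta}$. A difference quotient at $t=e^{-\kappa\beta/2}$ gives an exponential bound for the change in $k'(0)$ too. Letting $\beta'\to\infty$, we find $\langle H\rangle_\beta-E_0\le Ce^{-\kappa\beta}$, where $E_0$ is the ground-state energy. Integration over $\beta$ gives
$$Z_\beta(0)=e^{-\beta E_0}[1+O(e^{-\kappa\beta})].$$

With a twist, $Z_\beta(\theta)=Z_\beta(0)\langle e^{-i\sum_i\theta_iw_i}\rangle$. In the static model $\bar w_i=0$ for $i\ge1$, so (10) yields
$$Z_{2L}(\theta)/Z_L(\theta)^2\ge1-Ce^{-\kappa L}.\tag{14}$$
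The left side is the sum of the squared Gibbs probabilities at $\beta=L$. A single state therefore carries all but $Ce^{-\kappa L}$ of the weight. It is the unique ground state, and its gap is at least $\kappa/2$ for large $L$. A twist cannot increase the partition function of a sector, so this state still has $c(X)$ atoms. This proves (b).

For (c), increase $\delta_a$ by $1$ in $n=\lceil L^{5d}\rceil$ equal steps, each held for imaginary time $L$. This system deforms admissibly into the linear ramp, which has $B_0=0$ and $M_0=e_a$. By (13), $\bar w_i=-\partial c/\partial M_{ai}$. By (10), the phase of $Z(\theta)$ winds $-\bar w_i$ times as $\theta_i$ increases by $2\pi$.

On the other hand, (14) shows that each normalized factor $e^{-LH}$ is within $Ce^{-\kappa L}$ of the ground-state projection in trace norm. The gap gives $\|\partial_{\delta_a}\Psi\|\le CN$ in the parallel-transport gauge, so successive overlaps are $1+O(N^2/n^2)$. Since $N^2/n\to0$, $Z(\theta)$ is a positive multiple of $\exp(i\oint A_{\delta_a}d\delta_a)+o(1)$, uniformly in $\theta$. The winding number of this Berry phase is (2), which proves (c).

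*Edge states.—* Suppose that for no $\delta_a$ does the atom number of the cut torus jump in $(\mu-\epsilon,\mu+\epsilon)$. Adding or removing an atom then costs at least $\epsilon$. The zero-temperature Green functions are at most $(n_*+1)e^{-\epsilon|t-t'|}$, so their operator norms are at most $A'=2(n_*+1)|\Lambda|/\epsilon$.

Ramp $\delta_a$ linearly through one period in the cut system. Repeat the proof of Lemma 3 with these ground states as references and with cutoffs that depend only on time. Take $R$ a large multiple of $A'$, and $\beta$ a large multiple of $A'R$. Then $\|\mathcal K\|\le1/2$. Since $\mathcal A$ and $\mathcal K$ have bounded kernels, $\sup G\le C|\mathcal T|$, where $|\mathcal T|\le C|\Lambda|^3/\epsilon^2$.

Now measure $w_i$ in a slab far from the cut. By (9), its means in the cut and uncut systems differ by at most $C|\mathcal T|^2e^{-\kappa L}$. In the cut system $w_i=0$ identically. In the uncut system its mean is $-\mathcal C_{ai}+O(|\mathcal T|e^{-\kappa L})$ whenever this error is small. If $\mathcal C_{ai}\ne0$, these statements are compatible only if $\epsilon$ is exponentially small in $L$.

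Finally, by (7) and (9), the static densities of the cut and uncut tori differ by $O(e^{-\kappa r})$ at distance $r$ from the cut. The uncut ground state does not depend on $\mu$. Comparing the two sides of a jump completes the proof of (d), and of Theorem 1. ∎

*Mott insulators with a higher Chern number.—* The highest term of (3) does occur.

**Theorem 2.** Let $D=d$, let $v$ have a unique global minimum, which is nondegenerate, and let $J,U>0$. Let $\alpha/\varepsilon$ lie in a fixed compact set of invertible matrices. For all sufficiently small $\varepsilon$ there is a plateau with $\nu=|\det\alpha|$. Its form is $c(X)=\pm\det M$.

*Proof.* Shift $\delta$, $v$ and $\mu$ so that $\min v=v(0)=0$ and the kinetic operator is $-J\nabla^2\ge0$. Divide the lattice into cells $Q$ according to the integer point nearest to $\alpha x+\delta$. The cells have density $|\det\alpha|$ and size $O(\varepsilon^{-d})$. Let $q_x$ count the bonds from $x$ that leave its cell.

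Let $h_Q$ be the restriction of $-J\nabla^2+v$ to $Q$, and put $h_Q'=h_Q-(1+\sigma)Jq$. Fix $\sigma>0$ so small that $\sigma Jq\le v/2$. Then $h_Q'$ is the Neumann kinetic operator plus a potential of at least $v/2$.

Compare both with $h(s)=-J\nabla^2+\bar v(\alpha(x+s))$ on $\mathbb Z^d$. Here $\bar v$ is smooth on $\mathbb R^d$, equals $v$ near $0$, is positive elsewhere, and is constant outside a compact set. By the harmonic approximation [13], the low eigenvalues of $h(s)/\varepsilon$ converge to those of the oscillator at the minimum. So the lowest eigenvalue $e_1(s)$ is $O(\varepsilon)$, and the next is higher by at least $\kappa\varepsilon$.

Away from the well the potentials exceed a positive constant. By the Combes–Thomas estimate, the low eigenfunctions are $O(e^{-\kappa/\varepsilon})$ there, in particular where $q\ne0$. The two lowest eigenvalues of $h_Q$, $h_Q'$ and the corresponding $h(s)$ agree to this accuracy.

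Since $|\nabla\bar v|^2\le C\bar v$, we have $\pm\partial_s^kh(s)\le C_k\varepsilon^{k/2}(h(s)+\varepsilon)$ for all $k\ge1$. Perturbation theory gives $\partial_s^ke_1=O(\varepsilon^{1+k/2})$. But $e_1$ is $\mathbb Z^d$-periodic, so its oscillation is bounded by its derivatives of any one order. Hence $e_1(s)=e_*+O(\varepsilon^\infty)$, with $e_*=e_1(0)$.

Let $\varphi$ be the ground state of $h_Q$, and let $P$ project on $\varphi\otimes\varphi$. For two atoms, the one-body energy is at least $2e_1+\kappa\varepsilon(1-P)$, up to an exponentially small error. The interaction is $U$ times a projection $P'$, and ${\rm tr}\,PP'=\sum_x\varphi_x^4\ge1/|Q|$. Since $1-P+P'\ge\frac12{\rm tr}\,PP'$, the pair energy is at least $2(e_*+\gamma)$ with $\gamma=\kappa\varepsilon^{d+1}$. Averaging over pairs, $n\ge2$ atoms have energy at least $n(e_*+\gamma)$. The same holds with $h_Q'$ in place of $h_Q$.

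Take $\mu-e_*\in(\gamma/3,2\gamma/3)$. Each isolated cell then has the one-atom ground state $\varphi$, with energy $E\le-\gamma/4$. With $b(u)=\sum\bar u_xb_x$, its susceptibility $\chi_0=\int G\,dt$ satisfies
$$\langle u,\chi_0u\rangle=\frac{|\langle\varphi,u\rangle|^2}{|E|}+\sup_\Phi\frac{|\langle\varphi|b(u)|\Phi\rangle|^2}{\langle\Phi|H_Q-E|\Phi\rangle},$$
where $\Phi$ runs over two-atom states. Put $u=(Jq)^{1/2}f$. The first term is exponentially small. In the second, the numerator is at most $\|f\|^2J\langle\sum q_xn_x\rangle_\Phi$. By the bound for $h_Q'$, the denominator is at least $(1+\sigma)J\langle\sum q_xn_x\rangle_\Phi$. Thus $\|(Jq)^{1/2}\chi_0(Jq)^{1/2}\|<1$.

Take any finite union of cells, and let $T$ have entries $J$ on the bonds between them. Since $\pm T\le Jq$, the spectral radius of $\chi_0T$ is below $1$. This remains true at large finite $\beta$. Turn on the hopping $-rT$, $0\le r\le1$. Lemma 1 with $f=1$ gives $\chi_r\le\chi_0+\chi_0T\chi_r$ entrywise, so $\chi_r$ stays bounded as $\beta\to\infty$. By (6) and (7),
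$$\beta\,{\rm Var}\,N=\partial_\mu\langle N\rangle\le(n_*+1)\sum_{xy}(\chi_r)_{xy}.$$
For each $r$, all ground states therefore have the same atom number. By continuity it equals the number of cells. This gives $\nu=|\det\alpha|$. Since $e_*$ is continuous in $\alpha$, the formula holds for nearby $\alpha$ at the same $\mu$, which identifies $c$. ∎

For example, take a square cosine superlattice of unit period, rotated by a small angle $\vartheta$. Only $\alpha$ modulo integers matters, so there is a plateau at $\nu=\det(\alpha-\mathbb 1)=4\sin^2(\vartheta/2)$. Its second Chern number is $1$.

Theorem 2 also shows that the group of labels in (3) cannot be reduced. Suppose $\mathbb Z^d$ and the rows of $\alpha$ generate a dense subgroup of $\mathbb R^d$. Let $P=(P_0,P_1)$ be an integer matrix with $(P_0+P_1\alpha)/\varepsilon$ close to $\mathbb 1$. The potential $\phi\mapsto v(P_1\phi)$ then realizes $c(X)=\det(PX)$. Differences of the allowed choices for one row of $P$ include every integer vector with small image in $\mathbb R^d$. By density, these generate $\mathbb Z^{d+D}$. By multilinearity, the realized forms generate all integer alternating forms.

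*Experimental detection.—* Equation (3) is affine in each entry of $\alpha$, so finite differences along one plateau are exact. For $d=D=2$ and $\alpha={\rm diag}(\alpha_1,\alpha_2)$, four fillings give the second Chern number:
$$\frac{\nu(\alpha_1,\alpha_2)-\nu(\alpha_1',\alpha_2)-\nu(\alpha_1,\alpha_2')+\nu(\alpha_1',\alpha_2')}{(\alpha_1-\alpha_1')(\alpha_2-\alpha_2')}.\tag{15}$$

These fillings can be read in a trap. Suppose the local chemical potential stays within the neighbourhood of Theorem 1 on a cube of side $r$. On a large torus, switch the trap on inside that cube only. This is an admissible deformation, so $N$ is unchanged. By (9), the number of atoms outside the cube changes by $O(r^{d-1})$. By (7) and (9), the actual trapped cloud has the same number inside the cube, up to the same error. Averaged over $\delta$, the cube therefore holds $\nu r^d+O(r^{d-1})$ atoms. Irrational $\alpha$ follows by rational approximation.

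In summary, every density plateau of the superlattice BH model is a gapped insulator labelled by an integer alternating form. This form fixes the filling, the Chern numbers and the presence of edge states at any finite repulsion and in any dimension. Theorem 1 takes the plateau as its input and does not locate its boundaries. The proof uses unfrustrated hopping and on-site repulsion within one species. It applies to each component of the decoupled mixture of [1], but does not cover interspecies interactions.
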